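# Hypergraphs of large uniformity jump only once

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the set of Turán densities of $r$-uniform hypergraphs for all sufficiently large $r$: it is $\{0\}\cup[r!/r^r,1]$. This solves Erdős's jump problem completely in large uniformity. We also prove that $4!/4^4$ is not a jump for $4$-graphs, which disproves the case $r=4$ of a conjecture of Erdős. Finally, we prove that $3/8$ is not a jump for $3$-graphs, which disproves a conjecture of Liu and Mubayi.

## 1. Introduction

Let $\Pi^{(r)}$ be the set of Turán densities $\pi(\mathcal F)$ of all families $\mathcal F$ of $r$-graphs, where $\mathcal F$ may be infinite or empty. A number $\alpha\in[0,1)$ is a *jump* for $r$-graphs if $\Pi^{(r)}\cap(\alpha,\alpha+c)=\emptyset$ for some $c>0$.

For graphs, every $\alpha$ is a jump. Erdős [3] proved that $\Pi^{(r)}\cap(0,r!/r^r)=\emptyset$. He conjectured that every $\alpha$ is a jump for every $r$, and offered a separate prize for the value $\alpha=r!/r^r$. That value motivates the work of Chao and Yu [2] on families with Turán density $r!/r^r$. As they recall, it is a jump exactly when some finite family, all of whose members have blow-up density above $r!/r^r$, has Turán density $r!/r^r$.

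The best previous results are as follows.

- Frankl and Rödl [5] proved that non-jumps exist for every $r\ge3$. Peng [10] showed that if $c\,r!/r^r$ is a non-jump for $r$-graphs, then $c\,s!/s^s$ is a non-jump for $s$-graphs whenever $s\ge r$.
- Liu and Pikhurko [9] proved that $[1-\delta_r,1]\subseteq\Pi^{(r)}$ for some small $\delta_r>0$, for every $r\ge3$.
- Gu [7] showed that $r!/r^r$ is a non-jump for $r\ge5$ (see [6, Theorem 3]).
- Gillott and Randall Shaw [6] proved that, for an absolute constant $C>0$ and all large $r$, every number in $[\frac92\,r!/r^r,\,C]$ is a non-jump.
- The smallest known non-jump for $r=4$ was $3/16$, due to Randall Shaw [12]. For $r=3$ it was $4/9$, due to Liu and Mubayi [8], who conjectured that every smaller number is a jump.
- Baber and Talbot [1] proved that all numbers in $[0.2299,0.2316)$ and $[0.2871,8/27)$ are jumps for $r=3$.

The set $\Pi^{(r)}$ was not known for any $r\ge3$. Our main result determines it for all but finitely many $r$.

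**Theorem 1.** *There is $r_0$ such that, for every $r\ge r_0$,*
$$\Pi^{(r)}=\{0\}\cup[r!/r^r,\,1].$$
*In particular, $\alpha\in[0,1)$ is a jump for $r$-graphs if and only if $\alpha<r!/r^r$.*

By [1], this conclusion is false for $r=3$. In small uniformity we prove two further results.

**Theorem 2.** *The number $4!/4^4=3/32$ is not a jump for $4$-graphs. Hence $r!/r^r$ is the smallest non-jump for every $r\ge4$.*

**Theorem 3.** *The number $3/8$ is not a jump for $3$-graphs.*

Thus the finite families in the criterion above do not exist for any $r\ge4$. We do not decide whether $2/9$ is a jump for $r=3$.

Theorem 1 is proved in Sections 3 and 4. Theorems 2 and 3 are proved independently of it in Sections 5–7.

## 2. Preliminaries

For a finite $k$-graph $G$, put $P_G(x)=\sum_{e\in G}\prod_{v\in e}x_v$. Unless stated otherwise, a *weighting* of a $k$-graph is a nonnegative vector on its vertices with **total weight $k$**. Let $\rho(G)$ be the maximum of $P_G$ over all weightings. A nonempty $k$-partite $k$-graph has $\rho=1$.

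The *blow-up density* of $G$ is $b(G)=\rho(G)\,k!/k^k$. It is the largest probability that $k$ independent, identically distributed vertices form an edge. Let $R_k$ and $\Lambda_k$ be the closures of the sets of values of $\rho$ and $b$ on $k$-graphs. The only external result we need is the following.

**Theorem (Pikhurko [11, Corollary 4 and Theorem 24]).** *For $r\ge3$ we have $\Pi^{(r)}=\Lambda_r$.*

We use four elementary facts.

**(F1)** For hypergraphs $G,H$ on disjoint vertex sets, let $G*H=\{e\cup f:e\in G,\ f\in H\}$. Then $\rho(G*H)=\rho(G)\rho(H)$, as one sees by optimizing the two total weights (see [6, Lemma 7]). Hence $R_kR_l\subseteq R_{k+l}$ and $R_k\subseteq R_{k+1}$.

**(F2)** Let $P\neq0$ be a homogeneous multilinear polynomial of degree $k$ with nonnegative coefficients, and let $x$ maximize $P$ over weightings. Then $x_v$ equals the proportion of $P(x)$ contributed by the monomials containing $v$. Indeed, Lagrange multipliers and Euler's identity give $x_v\partial_vP=x_vP$.

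**(F3)** Suppose that every edge of a $3$-graph $C$ has exactly one vertex in a set $S$, and that the link of each vertex of $S$ is bipartite. If $S$ has weight $s$, then $P_C\le s\left(\frac{3-s}2\right)^2\le1$.

**(F4)** Let $t\in\mathbb R^3$ have sum zero and Euclidean norm $|t|$. Put $\Delta(t)=(t_1-t_2)(t_2-t_3)(t_3-t_1)$. Then
$$\prod_i(a+t_i)=a^3-\tfrac a2|t|^2+t_1t_2t_3,\qquad \Delta(t)^2+27(t_1t_2t_3)^2=\tfrac12|t|^6 .$$
In particular $|t_1t_2t_3|\le|t|^3/(3\sqrt6)$. Also $t_i^2\le\frac23|t|^2$, and if all $a+t_i\ge0$ then $|t|\le\sqrt6\,a$.

## 3. An interval starting at the smallest positive density

The main step towards Theorem 1 is the following.

**Proposition 4.** *There are $k$ and $\varepsilon_0>0$ such that $[1,1+\varepsilon_0]\subseteq R_k$.*

We first construct four $3$-graphs, each with $\rho\le1$, for which the maximum of a positive combination of their polynomials can be raised in arbitrarily small steps. We then combine them into one hypergraph that has $\rho=1$ exactly until this maximum reaches a threshold.

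### 3.1. Small steps

A *system* is a quadruple $\mathcal C=(C_1,\dots,C_4)$ of $3$-graphs on a common vertex set, with all $\rho(C_i)\le1$. For a weighting $x$, let $c(x)=(P_{C_i}(x))_{i\le 4}\in[0,1]^4$. For $\theta\in\mathbb R_{>0}^4$, put
$$V_\theta(\mathcal C)=\max_x\ \theta\cdot c(x).$$

**Lemma 5.** *There are $\theta^*\in\mathbb R^4_{>0}$, a neighbourhood $\Theta$ of $\theta^*$, and $\gamma,\varepsilon>0$ with the following property. For every $\delta>0$ there are systems $\mathcal C_0,\dots,\mathcal C_N$ such that, for all $\theta\in\Theta$ and $j<N$,*
$$V_\theta(\mathcal C_0)\le\gamma-\varepsilon,\qquad V_\theta(\mathcal C_N)\ge\gamma+\varepsilon,\qquad V_\theta(\mathcal C_{j+1})\le V_\theta(\mathcal C_j)+\delta .$$

The first two $3$-graphs below are the two halves of the circle construction of Frankl and Füredi [4]. The recursion is modelled on Shearer's work on spectral radii of caterpillars [13]. Overlapping recursive tails are also used in [9].

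*Proof.* Write $\kappa=\theta_2^2/(12\theta_1)$ and $\eta=(\theta_3/3\kappa)^3$. Define $\theta^*$ by $\theta_1=1$, $\theta_2=1/10$, $\eta=1/100$ and $\theta_4=10^{-7}\kappa$. Take a compact neighbourhood $\Theta\subset\mathbb R^4_{>0}$ on which
$$\theta_2+\theta_3+\theta_4<\theta_1/8,\qquad 0.0099\le\eta\le0.0101,\qquad \theta_4\le2\cdot10^{-7}\kappa .$$

*The trees.* For $d\in\{0,\dots,70\}^\ell$, let $H_d$ be the following $3$-graph. It has the path edges $a_ja'_ja_{j+1}$ for $1\le j\le\ell$. It also has $d_j$ further edges through $a_j$, each using two new vertices. Define
$$\mu_{\ell+1}=1,\qquad \mu_j=1-d_j\eta-\eta/\mu_{j+1}.$$
By downward induction, $1/4\le\mu_j\le1$. Moreover $\mu_j\ge0.9$ if $d_j=0$, and $\mu_j\le1/3$ if $d_j=70$.

By AM–GM, for $u,v,w\ge0$ and $\mu>0$,
$$\theta_3uvw-\kappa v^3-\kappa\mu w^3\le\kappa\eta u^3/\mu,$$
with equality when $v=(\eta/\mu)^{1/3}u$ and $w=(\eta/\mu^2)^{1/3}u$. Eliminating edges from the leaves towards $a_1$ gives
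$$\max\Big\{\theta_3P_{H_d}(x)-\kappa\sum_{v\in V(H_d)}x_v^3\ :\ x\ge0,\ x_{a_1}=t\Big\}=-\kappa\mu_1t^3. \tag{1}$$
In the maximizer, every vertex has at most $0.55$ times the weight of its parent $a_j$. Each $a_j$ has at most $142$ children, so the total weight is at most $200t$.

*The systems.* Let $A$ be a linearly ordered set consisting of $M$ extra vertices, then $V(H_d)$, then $M$ more extra vertices. Insert one new vertex in each gap of $A$ and one at each end, and call the set of these vertices $B$. Define four $3$-graphs on $A\cup B$:

- $C_1$ consists of the increasing triples of type $BAB$;
- $C_2$ consists of the increasing triples of type $ABA$;
- $C_3=H_d$;
- $C_4$ consists of the edges of $C_1$ containing $a_1$.

The tree $H_d$ is $3$-partite, so by (F3) these form a system $\mathcal C(d)$.

Let $\alpha$ and $\beta=3-\alpha$ be the weights of $A$ and $B$. If $\alpha\notin[1/2,3/2]$, then $P_{C_1}\le\alpha\beta^2/4\le27/32$, so $\theta\cdot c(x)<\theta_1$. A single edge of $C_1$ already gives $\theta_1$. We may therefore assume $\alpha\in[1/2,3/2]$.

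Partition $[-\alpha/2,\alpha/2]$ into consecutive intervals $I_a$ of lengths $x_a$, for $a\in A$. For $s\in I_a$, let $y(s)+\beta/2$ be the weight of the vertices of $B$ preceding $a$. For $v\in B$, let $s_v+\alpha/2$ be the weight of the vertices of $A$ preceding $v$. With integrals over $[-\alpha/2,\alpha/2]$,
$$P_{C_1}=\int\big(\beta^2/4-y(s)^2\big)\,ds,\qquad P_{C_2}=\sum_{v\in B}x_v\int_{s_v}^{\alpha/2}2s\,ds=\int2s\,y(s)\,ds .$$
Put $\lambda=\theta_2/\theta_1$. Since $y$ is constant on each $I_a$,
$$\begin{aligned}\theta_1P_{C_1}+\theta_2P_{C_2}&=\theta_1\alpha\beta^2/4+\kappa\alpha^3-\theta_1\int(y(s)-\lambda s)^2\,ds\\ &\le\theta_1\alpha\beta^2/4+\kappa\alpha^3-\kappa\sum_{a\in A}x_a^3 .\end{aligned}\tag{2}$$
Equality holds when $y$ equals $\lambda$ times the midpoint of $I_a$ on each $I_a$. These values are nondecreasing and lie in $[-\beta/2,\beta/2]$, so a suitable weighting of $B$ realizes them. Also $P_{C_4}\le x_{a_1}\beta^2/4$, and that weighting of $B$ gives equality if $I_{a_1}$ has midpoint $0$.

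For $\mu\in[1/4,1]$, define
$$W(\theta,\mu)=\max_{1/2\le\alpha\le3/2,\ \ 0\le t\le3}\Big(\theta_1\alpha\beta^2/4+\kappa\alpha^3+\theta_4\beta^2t/4-\kappa\mu t^3\Big).$$
We claim that
$$W(\theta,\mu_1)-\kappa/M^2\le V_\theta(\mathcal C(d))\le W(\theta,\mu_1). \tag{3}$$
The upper bound follows from (1) and (2).

For the lower bound, the maximizing $t$ satisfies $0<t^2=\theta_4\beta^2/(12\kappa\mu_1)<10^{-6}$. So the maximizer in (1) has total weight at most $1/5<\alpha/2$. Divide the remaining weight of $A$ between the two groups of extra vertices so that $I_{a_1}$ has midpoint $0$, and spread it evenly within each group. The cubes of these weights sum to at most $2(3/4)^3/M^2<1/M^2$. This proves (3).

*The sequence.* The function $W$ is continuous, and it is strictly decreasing in $\mu$. Put $\gamma=W(\theta^*,1/2)$. Choose $\varepsilon>0$ and shrink $\Theta$ so that $W(\theta,0.9)\le\gamma-\varepsilon$ and $W(\theta,1/3)\ge\gamma+2\varepsilon$ on $\Theta$. List the systems $\mathcal C(d)$ in lexicographic order of $d$. For large $M$, the first and last systems satisfy the required bounds by (3).

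Let $d'$ be the successor of $d$, with associated numbers $\mu'_i$. Let $j$ be the first position at which $d$ and $d'$ differ, so that $d_j'=d_j+1$. If $j<\ell$, then $d_{j+1}=70$ and $d'_{j+1}=0$, so
$$\mu'_j-\mu_j=\eta\big(-1+1/\mu_{j+1}-1/\mu'_{j+1}\big)\ge\eta(-1+3-10/9)>0 .$$
If $j=\ell$, then $\mu'_\ell=\mu_\ell-\eta$. Each $\mu_i$ is an increasing function of $\mu_{i+1}$, with derivative at most $16\eta<1/6$. Hence $\mu'_1\ge\mu_1-6^{1-\ell}$ in both cases. By (3) and the uniform continuity of $W$, the last required bound holds when $\ell$ and $M$ are large. ∎

### 3.2. A threshold hypergraph

**Lemma 6.** *Let $\Theta$ be a neighbourhood of $\theta^*\in\mathbb R_{>0}^4$, let $\gamma<\sum_i\theta_i^*$, and let $\varepsilon>0$. There is a uniform hypergraph with an edge partition $E_0,\dots,E_4$ such that the function*
$$\Phi(c)=\max_w\Big(P_{E_0}(w)+\sum_{i=1}^4c_iP_{E_i}(w)\Big),\qquad c\in[0,1]^4,$$
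*where $w$ ranges over weightings, has the following properties.*

*(a) We have $\Phi(c)\ge1$, with strict inequality if $\theta^*\cdot c>\gamma$.*

*(b) If $\Phi(c)>1$ and $w$ attains the maximum, then $(P_{E_i}(w))_{1\le i\le4}=\tau\theta$ for some $0<\tau\le1$ and some $\theta\in\Theta$ with $\theta\cdot c>\gamma-\varepsilon$.*

*Proof.* Put $\Gamma=\sum_i\theta_i^*-\gamma$. Let $n$ be large and let $J=3n+1$. Take three vertices $o_1,o_2,o_3$ and $J$ disjoint *blocks* of four vertices each. In each block, number the three splittings into two halves of size two. An *$i$-pair* of the block is a pair crossing its $i$th splitting.

There are two kinds of edges, both of size $2J+1$.

- An *ordinary* edge consists of some $o_i$ and one $i$-pair from every block.
- A *special* edge consists of $o_1,o_2,o_3$, all vertices of the first $n$ blocks, and one $1$-pair from each of the next $n$ blocks.

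There are $4^n$ special edges. Let $E_1,\dots,E_4$ be disjoint sets of ordinary edges through $o_1$, with $|E_i|=\lfloor4^n\theta_i^*/\Gamma\rfloor$. Let $E_0$ contain all other edges.

(a) Give each block vertex weight $1/2$. Give $o_1,o_2,o_3$ weights $s,\frac{1-s}2,\frac{1-s}2$. The resulting value is
$$1+s\,4^{-J}\Big(4^n(1-s)^2-\sum_i(1-c_i)|E_i|\Big).$$
It equals $1$ at $s=0$. If $\theta^*\cdot c>\gamma$, then $\sum_i(1-c_i)|E_i|<4^n$, so the value exceeds $1$ for small $s>0$.

(b) All asymptotics are for $n\to\infty$, uniformly in $c$ and $w$. Let $X_i=w_{o_i}$. Let $Q$ and $Q'$ be the total weights of the ordinary and the special edges, all counted with coefficient $1$. Thus $1<\Phi(c)\le Q+Q'$.

Put $\sigma=Q'/\Phi(c)$. The special edges form a $(2J+1)$-partite hypergraph, so $Q'\le1$ and $\sigma<1$. By (F2), $\sum_i X_i=1+2\sigma$. Likewise, the weight $s_h$ of block $h$ is $2+2\sigma$ for the first $n$ blocks, $2$ for the next $n$, and $2-2\sigma$ for the last $n+1$.

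Put $\xi_i=X_i/(1+2\sigma)$. Write the weights of the two halves in the $i$th splitting of block $h$ as $s_h(1\pm l_{ih})/2$. Then
$$Q=T\sum_{i=1}^3\xi_i\prod_h(1-l_{ih}^2),\qquad T=(1+2\sigma)(1-\sigma)^2(1-\sigma^2)^{2n}\le1 .$$
Since $1-\sigma<(1-\sigma)\Phi(c)\le Q\le T$, we get
$$1<(1+2\sigma)(1-\sigma)(1-\sigma^2)^{2n}\le\exp(\sigma-2n\sigma^2).$$
Hence $0<\sigma<1/(2n)$. In particular, all $X_i$ are positive. By AM–GM within the blocks,
$$\sigma\le Q'\le X_1X_2X_3\Big(\frac{1+\sigma}2\Big)^{4n}\le8\cdot16^{-n}X_1X_2X_3 .$$
For all $i$ and $h$, it follows that
$$\xi_il_{ih}^2\le1-Q<Q'=O(16^{-n}\xi_i).$$
So $l_{ih}=O(4^{-n})$, however small $\xi_i$ is.

Each vertex of block $h$ has weight $s_h(1\pm l_{1h}\pm l_{2h}\pm l_{3h})/4$, which is $\frac12+O(4^{-n})$. Put $\tau=X_14^{n-J}/\Gamma$. Each edge has $O(n)$ vertices, and $X_2X_3\le\frac14+o(1)$. Therefore
$$P_{E_i}(w)=\tau\theta_i\ \text{ with }\ \theta=\theta^*+o(1),\qquad Q'\le\tau(\Gamma+o(1)).$$
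Finally, $1<\Phi(c)=Q+Q'-\tau\sum_i(1-c_i)\theta_i$ and $Q\le1$. Thus $\sum_i(1-c_i)\theta_i<\Gamma+o(1)$, that is, $\theta\cdot c>\gamma-o(1)$. Any sufficiently large $n$ works. ∎

### 3.3. Proof of Proposition 4

Take $\theta^*,\Theta,\gamma,\varepsilon$ from Lemma 5. Then $\gamma+\varepsilon\le V_{\theta^*}(\mathcal C_N)\le\sum_i\theta_i^*$, so Lemma 6 applies. Fix the hypergraph it provides, and let $m$ be its uniformity.

Let $\mathcal C$ be a system on a set $Y$. For $1\le i\le4$, let $C_i'$ be the blow-up of $C_i$ on $Y\times\{1,2,3\}$ in which each vertex has three copies. Let $C_0'$ be the complete $3$-partite $3$-graph with parts $Y\times\{1\}$, $Y\times\{2\}$, $Y\times\{3\}$. Define the $(m+3)$-graph
$$G(\mathcal C)=\bigcup_{i=0}^4E_i*C_i' .$$
By (F2), an optimal weighting gives $Y\times\{1,2,3\}$ total weight $3$. Equalizing the three copies of each vertex of $Y$ preserves $P_{C_i'}$ for $i\ge1$, and it gives $P_{C_0'}$ its maximum value $1$. Hence
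$$\rho(G(\mathcal C))=\max_x\Phi(c(x)).$$

Given $\delta>0$, take the systems from Lemma 5 and put $\rho_j=\rho(G(\mathcal C_j))\ge1$. Lemma 6(b) gives $\rho_0=1$. By Lemma 6(a) and the continuity of $\Phi$,
$$\rho_N\ge\min\{\Phi(c):\theta^*\cdot c\ge\gamma+\varepsilon\}=:1+\varepsilon_0>1 .$$
Neither $m$ nor $\varepsilon_0$ depends on $\delta$.

If $\rho_{j+1}>1$, apply Lemma 6(b) to a pair $(w,x)$ attaining it. This gives
$$\rho_{j+1}\le P_{E_0}(w)+\tau V_\theta(\mathcal C_{j+1})\le P_{E_0}(w)+\tau V_\theta(\mathcal C_j)+\delta\le\rho_j+\delta .$$
The same bound is trivial if $\rho_{j+1}=1$. Thus every point of $[1,1+\varepsilon_0]$ is within $\delta$ of some $\rho_j$. Since $\delta$ is arbitrary, $[1,1+\varepsilon_0]\subseteq R_{m+3}$. ∎

## 4. Proof of Theorem 1

Clearly $0\in\Lambda_r\subseteq\{0\}\cup[r!/r^r,1]$. We must show that $\Lambda_r$ contains the whole interval.

**Step 1: small densities.** This step follows the argument of [6]. By Proposition 4 and (F1), there is $k$ with $[1,3]\subseteq R_k$. Large complete $s$-graphs show that $s^s/s!\in R_s\subseteq R_{r-k}$ for $1\le s\le r-k$. Consecutive numbers $s^s/s!$ have ratio $(1+1/s)^s<3$. So $R_r\supseteq[1,(r-k)^{r-k}/(r-k)!]$, and therefore
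$$[r!/r^r,\,3^{-k}]\subseteq\Lambda_r\qquad\text{for all large }r. \tag{4}$$

**Step 2: a map that raises densities.** For $r\ge2$ and $\beta\in[0,1]$, put
$$f_r(\beta)=\max_{0\le z\le1}\big(\beta(1-z)^r+rz(1-z)^{r-1}\big).$$
Replace each vertex of an $r$-graph $G$ by $M$ copies, and add one vertex whose link is complete. As $M\to\infty$, the blow-up density of the result tends to $f_r(b(G))$. Since $f_r$ is continuous, $f_r(\Lambda_r)\subseteq\Lambda_r$.

The map $f_r$ is strictly increasing and satisfies $f_r(\beta)\le\beta+1/2$. Differentiating at $z=0$ shows that $f_r(\beta)>\beta$ for $\beta<1$. So every orbit of $f_r$ tends to $1$.

Iterating $f_r$ on the interval (4), for one fixed large $r=k'$, gives a non-degenerate interval
$$I\subseteq\Lambda_{k'}\cap(3/4,1].$$

**Step 3: multiplying densities with almost no loss.**

**Lemma 7.** *For fixed $k_1,\dots,k_m\ge1$ there are numbers $p_r\to1$ such that $p_r\beta_1\cdots\beta_m\in\Lambda_r$ whenever $\beta_i\in\Lambda_{k_i}$ for all $i$.*

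*Proof.* Use the set of labels $\{0\}\cup([m]\times[N])$. Call a sequence of $r$ labels *good* if, for each $i$, some label $(i,j)$ occurs exactly $k_i$ times. Let $p_{r,N}$ be the largest probability that $r$ independent, identically distributed labels form a good sequence. Put $p_r=\sup_Np_{r,N}$.

Fix $N$ and give each nonzero label probability $1/r$. As $r\to\infty$, the counts of these labels converge to independent Poisson variables of mean $1$. Hence
$$\liminf_{r\to\infty}p_r\ge1-\sum_i\big(1-\exp(-1)/k_i!\big)^N .$$
Letting $N\to\infty$ gives $p_r\to1$.

Now let $G_i$ be a $k_i$-graph for each $i$. Take disjoint vertex classes indexed by the labels. The class $V_0$ has $M$ vertices. Each class $V_{ij}$ carries a blow-up of $G_i$ with $M$ copies of every vertex. Declare an $r$-set $e$ to be an edge if both of the following hold:

- its labels form a good sequence;
- for each $i$, if $j$ is least with $|e\cap V_{ij}|=k_i$, then $e\cap V_{ij}$ is an edge of the blow-up on $V_{ij}$.

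Conditioning on the labels shows that this $r$-graph has blow-up density at most $p_{r,N}\prod_i b(G_i)$. For the reverse bound, use optimal distributions on the labels and on each $G_i$, spread evenly over the copies and over $V_0$. The probability of a repeated vertex tends to $0$ as $M\to\infty$. Hence $p_{r,N}\prod_i b(G_i)\in\Lambda_r$, and the lemma follows because $\Lambda_r$ is closed. ∎

**Step 4: conclusion.** Let $\alpha\in[3^{-k},3/4]$. Complete graphs give $1-1/q\in\Lambda_2$, and the numbers $s=(1-1/q)^m$ are dense in $(0,1)$. Choose such an $s$ with $\alpha$ in the interior of $sI$. By Lemma 7, $p_r\,sI\subseteq\Lambda_r$ for some numbers $p_r\to1$. So a fixed neighbourhood of $\alpha$ lies in $\Lambda_r$ for all large $r$.

By compactness and (4), $[r!/r^r,3/4]\subseteq\Lambda_r$ for all large $r$. This interval contains $[\beta_0,f_r(\beta_0)]$, where $\beta_0=r!/r^r$. The images of $[\beta_0,f_r(\beta_0)]$ under the iterates of $f_r$ cover $[\beta_0,1)$. Since $\Lambda_r$ is closed, Theorem 1 follows. ∎

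## 5. A lemma on long cycles

Theorems 2 and 3 both use a long cycle of vertices. Write $x_+=\max(x,0)$.

**Lemma 8.** *Let $z_1,\dots,z_N\ge0$ be indexed cyclically, with sum $Z$. For $m\ge0$, put $E(m)=\sum_jz_j(m-z_{j+1})_+^2$. Then*

*(a) $E(m)\ge\min\{\frac9{16}Zm^2,\ \frac14m^3-Zm^2/N\}$;*

*(b) $E(m)\ge\min\{\frac19Zm^2,\ \frac58m^3-Zm^2/N\}$.*

*Proof.* By homogeneity we may assume $m=1$. Let $\Psi(z)$ equal $z$ on $[0,1/2]$, equal $1-1/(4z)$ on $[1/2,2/3]$, and equal $5/8$ for $z\geq 2/3$. Then $\Psi$ is nondecreasing and $\Psi(z)\le z$. We claim that
$$z(1-z')_+^2\ge\Psi(z)-\Psi(z')\qquad\text{for all }z,z'\ge0. \tag{5}$$
It suffices to treat $z'<z\le2/3$.

- If $z\le1/2$, the left side is at least $z-2zz'\ge z-z'$.
- If $z'\le1/2\le z$, AM–GM gives $z(1-z')^2+1/(4z)\ge1-z'$.
- If $z'\ge1/2$, then $8z^2(1-z)\ge1$. By AM–GM,
$$z(1-z')^2\ge4z(1-z)(z-z')\ge\frac{z-z'}{2z}\ge\frac{z-z'}{4zz'}.$$

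Let $\zeta=1/4$ for (a), and $\zeta=2/3$ for (b). If all $z_j\le\zeta$, then $E(1)\ge(1-\zeta)^2Z$. Otherwise, sum (5) along the cycle from a term exceeding $\zeta$ to a smallest term. This gives $E(1)\ge\Psi(\zeta)-Z/N$. ∎

In the next two sections, a vertex or a set of vertices appearing in a formula stands for its weight.

## 6. Proof of Theorem 2

We construct $4$-graphs $G_n$ with $1<\rho(G_n)\le1+6/n$ for all $n>40$. This proves the theorem for $r=4$, and (F1) then gives it for all $r\ge4$.

### 6.1. Four cones and one extra edge

Given a system $(C_1,\dots,C_4)$, add new vertices $o_1,\dots,o_4$. Let $G$ be the $4$-graph whose edges are $o_1o_2o_3o_4$ and all sets $\{o_i\}\cup e$ with $e\in C_i$.

**Lemma 9.** *If $\rho(G)>1$, there is a weighting $x$ of the system such that the numbers $D_i=1-P_{C_i}(x)$ and $y=\sqrt{D_1}+\sqrt{D_2}+\sqrt{D_3}$ satisfy*
$$27D_4+4y\le2-\rho(G).$$

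*Proof.* Take an optimal weighting of $G$. Write $\rho=\rho(G)$ and $\sigma=o_1o_2o_3o_4/\rho$, so that $\sigma<1$. By (F2), the four new vertices have total weight $S=1+3\sigma$. The other weights therefore have the form $(1-\sigma)x$, where $x$ has total weight $3$.

Put $\xi_i=o_i/S$ and $\beta=\xi_1\xi_2\xi_3\xi_4$. Since $S(1-\sigma)^3\le1$,
$$1<\rho\le1-\sum_i\xi_iD_i+S^4\beta. \tag{6}$$
In particular, $\beta>0$ and $\sigma>0$.

We have $\sigma\le S^4\beta\le((1+3\sigma)/4)^4$. The convex function $((1+3\sigma)/4)^4-\sigma$ is negative at $1/200$ and zero at $1$. Hence $\sigma<1/200$, which gives
$$S^4<1.07,\qquad S^4-1\le12.5\,\sigma\le13.5\,\beta .$$
By (F2) at $o_4$, we have $o_4\le\sigma+o_4(1-\sigma)^3$. Thus $o_4\le1/(3-3\sigma)$, and so $\xi_4\le1/3$.

Put $w=1-\xi_4\in[2/3,1)$, and write $\xi_1\xi_2\xi_3=\mu w^3/27$ with $0<\mu\le1$. Then $S^4-1\le\xi_4w^3/2$ and $\sum_{i\le3}1/\xi_i\le9/(\mu w)$. By Cauchy–Schwarz, $\sum_{i\le3}\xi_iD_i\ge\mu wy^2/9$. Now (6) gives
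$$0\le27D_4\le\mu\big(S^4w^3-3wy^2/\xi_4\big).$$
The bracket is nonnegative, so we may replace $\mu$ by $1$. Adding $4y$ and maximizing over $y$, we obtain
$$27D_4+4y\le S^4w^3+\frac{4\xi_4}{3w}\le1-\xi_4\Big(1+w+w^2-\frac{w^6}2-\frac4{3w}\Big).$$
The last bracket is increasing on $[2/3,1]$, and at $2/3$ it equals $49/729>1/20$. On the other hand, (6) gives $\rho-1\le1.07\,\xi_4/27<\xi_4/20$. The lemma follows. ∎

### 6.2. The construction

Take vertices $u_1,u_2,u_3$, $p_1,p_2,p_3$, $q_1,q_2$, and cyclically indexed vertices $z_1,\dots,z_{2n}$. Define
$$U_i=\{u_i,p_i\},\qquad U=U_1\cup U_2\cup U_3,\qquad K=\{p_1,p_2,p_3\},$$
$$T_1=\{q_1\},\qquad T_2=\{q_2\},\qquad T_3=\{z_1,\dots,z_{2n}\},$$
$$V_1=\{q_1\}\cup\{z_j:j\text{ odd}\},\qquad V_2=\{q_2\}\cup\{z_j:j\text{ even}\}.$$
We use five $3$-graphs on these vertices.

- For $i=1,2$, every edge of $C_i$ has exactly one vertex in $V_i$. The link of $q_i$ is complete bipartite with sides $U$ and $V_{3-i}$. The link of $z_j\in V_i$ is complete bipartite with sides $(U\setminus K)\cup\{z_{j+1}\}$ and $(V_{3-i}\setminus\{z_{j+1}\})\cup K$.
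- $C_3$ is complete $3$-partite with parts $U_{i+1}\cup T_i$, with indices modulo $3$.
- $C_0$ is complete $3$-partite with parts $U_i\cup T_i$.
- $C_4$ is obtained from $C_0$ by deleting all edges inside $U$ except $K$.

By (F3), $(C_1,C_2,C_3,C_4)$ is a system. Let $G_n$ be the $4$-graph built from it in Section 6.1.

For the lower bound, set $q_i=2/3$, $z_j=1/(3n)$, $p_i=1/(9n)$ and $u_i=1/3-p_i$. Then $P_{C_1}=P_{C_2}=P_{C_3}=1$ and $P_{C_4}=26/27+(9n)^{-3}$. Give $o_4$ weight $s$, and give each of $o_1,o_2,o_3$ weight $(1-s)/3$. For small $s>0$,
$$P_{G_n}=1+s\Big((9n)^{-3}-\frac{1-(1-s)^3}{27}\Big)>1 .$$

### 6.3. The upper bound

Take the weighting $x$ given by Lemma 9. It suffices to prove that $27D_4+4y\ge1-6/n$.

Put $\delta_i=(1-P_{C_i}(x))^{1/2}$ for $0\le i\le3$. Since $C_4\subseteq C_0$, Lemma 9 gives $27\delta_0^2+4y<1$. Hence
$$\delta_0\le\tfrac14,\qquad y\le\tfrac14,\qquad \delta_0+y\le\tfrac14+\delta_0-\tfrac{27}4\delta_0^2\le\tfrac{31}{108}.$$

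We need a stable form of AM–GM. Suppose that three nonnegative numbers $1+t_i$ have sum $3$ and product at least $1-\delta^2$, where $0\le\delta\le1/4$. By (F4), $\delta^2\ge|t|^2\big(\frac12-\frac{|t|}{3\sqrt6}\big)$. Using $|t|\le\sqrt6$ gives $|t|\le\sqrt6\,\delta\le\sqrt6/4$. Substituting this back gives
$$|t|^2\le\tfrac{12}5\delta^2,\qquad |t_i|\le\tfrac43\delta. \tag{7}$$

*The weights of the classes.* By (F3) and (7), $|V_i-1|\le\frac43\delta_i$ for $i=1,2$. Hence $|U-1|\le\frac43(\delta_1+\delta_2)\le\frac13$.

Put $e_i=U_i-U/3$ and $f_i=T_i-(3-U)/3$. The parts of $C_0$ have weights $1+e_i+f_i$, and those of $C_3$ have weights $1+e_{i+1}+f_i$. Taking differences of these weights produces the vectors $(e_{i+1}-e_i)_i$ and $(f_{i+1}-f_i)_i$, whose norms are $\sqrt3|e|$ and $\sqrt3|f|$. So (7) gives
$$|e|^2,\ |f|^2\le\tfrac45(\delta_0+\delta_3)^2 .$$
Consequently $|f_i|\le\frac34(\delta_0+\delta_3)$, and
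$$T_i\ge\tfrac23-\tfrac49(\delta_1+\delta_2)-\tfrac34(\delta_0+\delta_3)\ge\tfrac23-\tfrac34\cdot\tfrac{31}{108}>\tfrac49. \tag{8}$$

Also $U\le4/3$ and $|e|<0.26$. By (F4) and Cauchy–Schwarz,
$$27U_1U_2U_3\ge U^3-7|e|^2\ge U^3-27\delta_0^2-9\delta_3^2 .$$
We have $D_4=\delta_0^2+U_1U_2U_3-p_1p_2p_3$. Using $27p_1p_2p_3\le K^3$, $U^3\ge1+3(U-1)$ and $9\delta_3^2\le4\delta_3$, we get
$$27D_4+4\delta_3\ge1+3(U-1)-K^3. \tag{9}$$

*The weight of $K$.* For $i=1,2$, put
$$h_i=\frac{U-V_{3-i}}2,\qquad N_i=\Big(\sum_{z_j\in V_i}z_j(h_i-K+z_{j+1})^2\Big)^{1/2}.$$
Then $3(U-1)=2(h_1+h_2)$ and
$$P_{C_i}=V_i\Big(\frac{3-V_i}2\Big)^2-q_ih_i^2-N_i^2 .$$
By (8), $\delta_i^2\ge\frac49h_i^2+N_i^2$. Cauchy–Schwarz now gives
$$N_i+|h_i|\le\tfrac{\sqrt{13}}2\,\delta_i. \tag{10}$$

The vertices $z_j\in V_i$ have total weight at most $4/3-4/9<1$. Also $(K-z_{j+1})_+\le|h_i-K+z_{j+1}|+(h_i)_+$. With $E$ as in Lemma 8, Minkowski's inequality and (10) give
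$$\sqrt{E(K)}\le\sum_{i=1}^2\big(N_i+(h_i)_+\big)\le\tfrac{\sqrt{13}}8<\tfrac12. \tag{11}$$

Apply Lemma 8(a) with $m=\min(K,1)$, $N=2n$ and $Z=T_3\in[4/9,3]$. Since $E(m)\le E(K)$, it gives
$$m^3\le4E(K)+\frac6n\le\frac{13}{16}+\frac6n<1 .$$
So $m=K$, and $K^3\le2\sqrt{E(K)}+6/n$. By (11) and (10),
$$K^3-3(U-1)\le2\sum_{i=1}^2\big(N_i+(h_i)_+-h_i\big)+\frac6n\le4(\delta_1+\delta_2)+\frac6n .$$
Together with (9), this gives $27D_4+4y\ge1-6/n$, as required. ∎

## 7. Proof of Theorem 3

Let $n\ge2$. Take a vertex $u$ and cyclically indexed vertices $z_1,\dots,z_{3n}$. Put $V_i=\{z_j:j\equiv i\pmod 3\}$, with the index $i$ read modulo $3$.

Start with all triples that meet three of the four classes $\{u\},V_1,V_2,V_3$. For each $j$, delete the edge $uz_jz_{j+1}$ and add all triples $z_jz_{j+1}v$ with $v\in V_{j+1}\setminus\{z_{j+1}\}$. Call the resulting $3$-graph $F_n$.

In this section we use **total weight $4$**, so that $b(F_n)=\frac3{32}\max P_{F_n}$. It suffices to prove
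$$4<\max P_{F_n}\le4+1/n .$$

Write $u=1-3t$ and $V_i=1+t+e_i$, where $t\le1/3$ and $e_1+e_2+e_3=0$. Put $k_i=(V_i-u)/2=2t+e_i/2$. Then
$$P_{F_n}=u\sum_iV_iV_{i+1}+V_1V_2V_3+\sum_jz_jz_{j+1}(2k_{j+1}-z_{j+1}).$$
The last sum equals $\sum_iV_ik_{i+1}^2-L$, where $L=\sum_jz_j(k_{j+1}-z_{j+1})^2$. Expanding the remaining terms gives
$$u\sum_iV_iV_{i+1}+V_1V_2V_3=4-12t^2-8t^3-(1-t)|e|^2+e_1e_2e_3,$$
$$\sum_iV_ik_{i+1}^2=12t^2+12t^3+\tfrac{1-3t}4|e|^2+\tfrac14\sum_ie_ie_{i+1}^2 .$$
Since $\sum_ie_ie_{i+1}^2=\frac12(\Delta(e)-3e_1e_2e_3)$, we obtain the identity
$$P_{F_n}=4+4t^3-\frac{3-t}4|e|^2+\frac{5e_1e_2e_3+\Delta(e)}8-L. \tag{12}$$

For the lower bound, take $t=1/(2n-1)$ and all $z_j=2t$. Then $e=0$ and $L=0$, so $P_{F_n}=4+4t^3>4$.

For the upper bound, (F4) and Cauchy–Schwarz give $|5e_1e_2e_3+\Delta(e)|\le|e|^3$. Thus (12) implies
$$P_{F_n}\le4+4t^3-\varphi(|e|)-L,\qquad\text{where }\ \varphi(a)=\tfrac23a^2-\tfrac18a^3 .$$
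The function $\varphi$ is increasing on $[0,32/9]$, and $|e|\le\sqrt6(1+t)<32/9$. So $P_{F_n}\le4$ when $t\le0$.

Suppose that $t>0$. Put $k=2t\le2/3$, so that $4t^3=k^3/2$. Write $\min_ie_i=-2ks$ with $s\ge0$. By (F4), $|e|\ge\sqrt6\,ks$. If $s\ge1$, then $\varphi(|e|)\ge\varphi(\sqrt6\,k)\ge4k^3$, and so $P_{F_n}\le4$.

Assume now that $s<1$. Then
$$\varphi(|e|)\ge\varphi(\sqrt6\,ks)\ge k^3(6s^2-2s^3).$$
Let $m=\min_ik_i=k(1-s)$. The cycle has total weight $Z=3+3t$, which satisfies $6m\le Z\le4$. Lemma 8(b) gives
$$L\ge E(m)\ge\tfrac58k^3(1-s)^3-\tfrac1n .$$
Combining these bounds,
$$P_{F_n}\le4+\frac1n-\frac{k^3}8\big(1-15s+63s^2-21s^3\big).$$
For $s\le1/4$, the bracket is at least $1-15s+57s^2$, which is positive because its discriminant is negative. For $1/4\le s<1$, we have $63s-21s^2>14$, so the bracket exceeds $1-s>0$. Hence $P_{F_n}\le4+1/n$. ∎

## 8. Open problems

The proof of Theorem 1 gives a very large $r_0$, while [1] shows that $r_0\ge4$. In view of Theorem 2, it is natural to ask whether $\Pi^{(4)}=\{0\}\cup[3/32,1]$.

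For $3$-graphs, the smallest non-jump now lies in $[2/9,3/8]$. Whether it equals $2/9$ is the only remaining case of Erdős's question about $r!/r^r$.

## References

1. R. Baber and J. Talbot, *Hypergraphs do jump*, Combin. Probab. Comput. 20 (2011), 161–171.
2. T.-W. Chao and H.-H. H. Yu, *When entropy meets Turán: new proofs and hypergraph Turán results*, arXiv preprint, December 2024.
3. P. Erdős, *On extremal problems of graphs and generalized graphs*, Israel J. Math. 2 (1964), 183–190.
4. P. Frankl and Z. Füredi, *An exact result for 3-graphs*, Discrete Math. 50 (1984), 323–328.
5. P. Frankl and V. Rödl, *Hypergraphs do not jump*, Combinatorica 4 (1984), 149–159.
6. B. Gillott and B. Randall Shaw, *A note on hypergraph non-jumps*, arXiv:2612.05804.
7. Q. Gu, *Counterexamples to Erdős Problem 1075*, 2026, as cited in [6].
8. X. Liu and D. Mubayi, *The number 4/9 is a non-jump for 3-graphs*, arXiv:2605.13567.
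9. X. Liu and O. Pikhurko, *Intervals of hypergraph Turán densities*, arXiv:2605.25914.
10. Y. Peng, *On jumping densities of hypergraphs*, Graphs Combin. 25 (2009), 759–766.
11. O. Pikhurko, *On possible Turán densities*, Israel J. Math. 201 (2014), 415–454.
12. B. Randall Shaw, *Minimal hypergraph non-jumps*, European J. Combin. 137 (2026), 104400.
13. J. B. Shearer, *On the distribution of the maximum eigenvalue of graphs*, Linear Algebra Appl. 114/115 (1989), 17–20.
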